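\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\begin{document}

\title{Compression of wreath products by counting cells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parindent=0in
\parskip=6pt

\begin{abstract}
We give a short, self-contained proof of Li's lower bound for the $L_p$ compression exponent of a wreath product $G\wr H$. The lifting of cut measures is replaced by a Hamming distance attached to an arbitrary partition of $H$. Partitions into two cells give Li's theorem. With finer partitions, the same map shows that the $L_1$ compression exponent of $G\wr H$ is the minimum of those of $G$ and $H$. In particular, $\Z\wr(\Z\wr\Z)$ has Hilbert compression exponent exactly $1/2$.
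\end{abstract}

\section{Introduction}

Let $G$ and $H$ be finitely generated groups, and let $G^{(H)}$ be the countable group of functions $f:H\to G$ that equal $e_G$ outside a finite set. An element $(f,x)$ of the wreath product $G\wr H=G^{(H)}\rtimes H$ consists of a configuration of lamps $f$ and a position $x$ of the lamplighter. A standard generator either moves the lamplighter along an edge of the Cayley graph of $H$, or multiplies the lamp $f(x)$ by a generator of $G$. We write $d$ for all word metrics. For $u=(f,x)$ and $v=(g,y)$, put
\[
 S=S(u,v)=\{x,y\}\cup\{z\in H: f(z)\neq g(z)\}.
\]
If $W(u,v)$ is the length of a shortest walk in $H$ from $x$ to $y$ that visits all of $S$, then
\begin{equation}\label{eq:word}
 d(u,v)=W(u,v)+\sum_{z\in H}d(f(z),g(z)).
\end{equation}

Following Guentner and Kaminker \cite{GuKa}, the $L_p$ compression exponent $\alpha_p^*(\Gamma)$ of a finitely generated group $\Gamma$ is the supremum of those $c\in[0,1]$ such that some Lipschitz map $F:\Gamma\to L_p$ satisfies $\|F(u)-F(v)\|_p\gtrsim d(u,v)^c$ for all $u\ne v$. Here $\gtrsim$ and $\lesssim$ hide positive factors that do not depend on the points. We use two classical facts about $L_p=L_p[0,1]$: it contains an isometric copy of every separable subspace of any $L_p(\mu)$, and it contains an isometric copy of $L_2$ (see e.g.\ \cite{Wo}). By the first, any $L_p(\mu)$ may serve as the target of $F$.

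Cornulier, Stalder and Valette \cite{CoStaVa} proved that the Haagerup property and coarse embeddability into Hilbert space pass from $G$ and $H$ to $G\wr H$. Their tool is a construction that lifts a measure on the cuts of $H$ to a measure on the cuts of $G\wr H$. Li used this construction to prove the following quantitative theorem.

\begin{thm}[{Li \cite[Theorem 1.1]{Li}}]\label{thm:li}
For all finitely generated groups $G,H$ and all $p\geq1$,
\[
 \alpha_p^*(G\wr H)\geq\max\left\{\frac1p,\frac12\right\}\cdot
 \min\left\{\alpha_1^*(G),\frac{\alpha_1^*(H)}{1+\alpha_1^*(H)}\right\}.
\]
\end{thm}

Li's proof symmetrizes a cut measure on $H$, builds the lifted measure space, and identifies its metric by a case analysis. It then adds a coordinate that counts lamps, and passes from an auxiliary lamplighter metric to $G\wr H$ by a theorem of Naor and Peres \cite[Theorem 3.3]{NaPe1}. Cave, Dreesen and Khukhro \cite{CaDrKh} extended the bound to wreath products of metric spaces, quoting the lifting theorem of \cite{CoStaVa}. Genevois \cite{Ge} used a product of median spaces to prove $\alpha_1^*(G\wr H)\geq\frac12\min\{\alpha_1^*(G),\alpha_1^*(H)\}$, an estimate that also follows from Theorem~\ref{thm:li}.

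Our proof, in Section 2, needs no lifted measure, no auxiliary lamplighter metric and no earlier result on wreath products other than \eqref{eq:word}. Given a partition of $H$, we write a star on the cell that contains the lamplighter, and on every other cell we write the lamps it contains. Two elements are compared by counting the cells on which they disagree. This count is a Hamming distance, so it is an $\ell_1$ distance from the outset.

The count makes sense for any number of cells. In Section 3 we change the partitions, keep the map, and obtain the optimal form of the theorem for $p=1$.

\begin{thm}\label{thm:exact}
For all finitely generated groups $G,H$,
\[
 \alpha_1^*(G\wr H)=\min\{\alpha_1^*(G),\alpha_1^*(H)\}.
\]
Consequently $\alpha_p^*(G\wr H)\geq\max\{1/p,1/2\}\cdot\min\{\alpha_1^*(G),\alpha_1^*(H)\}$ for all $p\geq 1$.
\end{thm}

The equality was known for $H$ of polynomial growth \cite{NaPe1,NaPe2}, and an equivariant version for free $H$ is in \cite{CoStaVa}. We know of no earlier proof for general $H$. The proof of Theorem~\ref{thm:li} does not depend on it.

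\begin{rmk}
Let $G_1=\Z\wr\Z$ and $G_{k+1}=\Z\wr G_k$. Li obtained $\alpha_1^*(G_k)\geq1/k$ and $\alpha_2^*(G_2)\geq1/4$, and asked whether $\inf_k\alpha_1^*(G_k)>0$ \cite[Remark 1.1]{Li}. Theorem~\ref{thm:exact} gives $\alpha_1^*(G_k)=1$ and $\alpha_2^*(G_k)\geq1/2$ for every $k$. Arzhantseva, Guba and Sapir \cite{ArGuSa} proved that $\alpha_2^*(G_2)\leq1/2$. Since $G_k$ contains $G_2$ isometrically for $k\geq2$, all these groups have Hilbert compression exponent exactly $1/2$.
\end{rmk}

\begin{rmk}
Several ingredients have earlier sources. For partitions into two cells, our distance agrees up to a factor of $2$ with the lifted metric of \cite{CoStaVa,Li}; what is simplified there is the way it is realized in $L_1$. Recording the lamps on sets away from the lamplighter is an idea of Naor and Peres \cite{NaPe1,NaPe2}, who used balls in groups of polynomial growth. The summand $\phi\circ f$ below also comes from \cite{NaPe1}, and we bound the word metric by the embedded distance as in \cite{CaDrKh}. The description of $L_1$ distances by level sets is classical \cite{DeLa}. Random partitions at all scales go back at least to \cite{Ba}, and the resulting random trees were applied to lamplighters in \cite{BaMoScZs}. The partitions of Section 3 are a continuous form of the coordinate sampling in \cite{InMo}. Unlike those of \cite{Ba}, they may have unbounded cells, because we only need them to separate the points of $S$.
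\end{rmk}

\section{The $L_p$ compression bound}

The lower bounds in both theorems are trivial if $\alpha_1^*(G)$ or $\alpha_1^*(H)$ is zero. We therefore fix $0<a<\alpha_1^*(H)$ and $0<b<\alpha_1^*(G)$, together with Lipschitz maps $\psi:H\to L_1$ and $\phi:G\to L_1$, normalized so that
\[
 \|\psi(x)-\psi(y)\|_1\geq d(x,y)^a,\qquad
 \|\phi(\gamma)-\phi(\gamma')\|_1\geq d(\gamma,\gamma')^b,\qquad \phi(e_G)=0.
\]
We regard each $\psi(x)$ as a Borel function on $[0,1]$. We will use that $(\sum t_i)^c\leq\sum t_i^c$ for $t_i\geq0$ and $0<c\leq1$.

Consider partitions $P_\omega$ of $H$, indexed by the points of a $\sigma$-finite measure space $(\Omega,\mu)$. Write $x\sim_\omega y$ if $x$ and $y$ lie in the same cell of $P_\omega$, and let $N_\omega(S)$ be the number of cells that meet $S$.

\begin{prop}\label{prop:cells}
Suppose that the sets $\{\omega:x\not\sim_\omega y\}$ are measurable and have measure $\lesssim d(x,y)$. Then there is a Lipschitz map $F:G\wr H\to L_1$ such that, for all $u=(f,x)$ and $v=(g,y)$,
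\begin{equation}\label{eq:main}
 \|F(u)-F(v)\|_1\geq\int_\Omega\big(N_\omega(S)-1\big)\,d\mu(\omega)+\sum_{z\in H}d(f(z),g(z))^b.
\end{equation}
\end{prop}

\begin{proof}
For $C\subset H$, let $f_C\in G^{(H)}$ equal $f$ on $C$ and $e_G$ elsewhere. Define the \emph{record} of $u$ on $C$ by
\[
 R_C(u)=\begin{cases}*&\text{if }x\in C,\\ f_C&\text{if }x\notin C.\end{cases}
\]
If $C$ contains both of $x,y$, then $R_C(u)=R_C(v)$. If it contains exactly one of them, the records differ. If it contains neither, they differ precisely when $C$ meets $S$. Hence
\begin{equation}\label{eq:count}
 h_\omega(u,v):=\#\{C\in P_\omega:R_C(u)\neq R_C(v)\}=N_\omega(S)-\1_{\{x\sim_\omega y\}}.
\end{equation}

We write this Hamming distance in coordinates in the usual way. Enumerate $H$, name each cell $C$ by its first element $\min C$, let $e$ be the identity of $G\wr H$, and set
\[
 V_\omega(u)=\frac12\sum_{C\in P_\omega}\left(\delta_{(\min C,\,R_C(u))}-\delta_{(\min C,\,R_C(e))}\right)
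 \in\ell_1\big(H\times(G^{(H)}\cup\{*\})\big).
\]
Only finitely many terms are nonzero, and $\|V_\omega(u)-V_\omega(v)\|_1=h_\omega(u,v)$. Each coordinate of $V_\omega(u)$ depends only on the restriction of $\sim_\omega$ to a finite set, so it is measurable in $\omega$. Define
\[
 F(u)=\big(\omega\mapsto V_\omega(u)\big)\oplus(\phi\circ f)\in L_1(\mu;\ell_1)\oplus_1\ell_1(H;L_1).
\]
The target is an $L_1$ space, and
\[
 \|F(u)-F(v)\|_1=\int_\Omega h_\omega(u,v)\,d\mu(\omega)+\sum_{z\in H}\|\phi(f(z))-\phi(g(z))\|_1.
\]
If $u$ and $v$ differ by a generator that changes a lamp, then $S=\{x\}$, the integral is zero, and the sum is at most the Lipschitz constant of $\phi$. If they differ by a step of the lamplighter, then $S=\{x,y\}$, the sum is zero, and the integral is $2\mu\{\omega:x\not\sim_\omega y\}\lesssim1$. As $F(e)=0$, this shows that $F$ does take values in the stated space and is Lipschitz. Finally, \eqref{eq:count} gives \eqref{eq:main}.
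\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:li}]
Let $\Omega=[0,1]\times\R$ with Lebesgue measure. For $\omega=(s,t)$, partition the points $z\in H$ according to whether or not $\psi(z)(s)>t$. Then $\{\omega:x\not\sim_\omega y\}$ is the region between the graphs of $\psi(x)$ and $\psi(y)$, whose area is $\|\psi(x)-\psi(y)\|_1$. Thus Proposition~\ref{prop:cells} applies.

Let $u\neq v$ and $\Delta=\|F(u)-F(v)\|_1$. We have $N_\omega(S)\geq2$ whenever $P_\omega$ separates two points of $S$. Applying this to a pair at maximal distance, we get from \eqref{eq:main} that
\[
 \Delta\geq(\diam S)^a+\sum_{z\in H}d(f(z),g(z))^b.
\]
Every nonzero term on the right is at least $1$, so $\Delta\geq1$ and $|S|\leq\Delta+2\leq3\Delta$. Visiting the points of $S$ in any order on the way from $x$ to $y$, we obtain
\[
 d(u,v)\leq|S|\diam S+\sum_{z\in H}d(f(z),g(z))\leq3\Delta^{1+1/a}+\Delta^{1/b}.
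\]
Hence $\Delta\geq(d(u,v)/4)^c$ with $c=\min\{b,a/(1+a)\}$. Letting $a\uparrow\alpha_1^*(H)$ and $b\uparrow\alpha_1^*(G)$ proves the case $p=1$.

The passage to general $p$ is standard (see \cite{NaPe2,Li}). Put $q=\min\{p,2\}$ and define $T:L_1\to L_q([0,1]\times\R)$ by $Tw(s,t)=\1_{\{t<w(s)\}}-\1_{\{t<0\}}$. The same area computation gives $\|Tw-Tw'\|_q=\|w-w'\|_1^{1/q}$. A word metric satisfies $d^{1/q}\leq d$, so composing with $T$ keeps a map on a group Lipschitz, while dividing its exponent by $q$. For $p>2$, compose further with an isometric embedding of $L_2$ into $L_p$. In all cases,
\begin{equation}\label{eq:p}
 \alpha_p^*(G\wr H)\geq\max\left\{\frac1p,\frac12\right\}\alpha_1^*(G\wr H),
\end{equation}
which completes the proof.
\end{proof}

\section{The exact $L_1$ compression exponent}

With two cells, $N_\omega(S)-1$ never exceeds $1$, and we used it only to detect the diameter of $S$. If many cuts are made at once, it detects the length of a spanning tree of $S$. To choose the cuts we use the Poisson process of unit intensity on $[0,1]\times\R$ (see \cite{Ki}). All we need is that this is a random sequence of points $\Pi$ such that $\PP(\Pi\cap B=\emptyset)=e^{-\operatorname{area}(B)}$ for every Borel set $B$.

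\begin{proof}[Proof of Theorem~\ref{thm:exact}]
By \eqref{eq:word}, $G\wr H$ contains isometric copies of $G$ and $H$, which gives the upper bound.

For the lower bound, fix $0<\theta<1$. For $\omega=(\Pi,r)$ with $r>0$, declare that $x\sim_\omega y$ if
\[
 \psi(x)(s)>rt\iff\psi(y)(s)>rt\qquad\text{for all }(s,t)\in\Pi.
\]
This is an equivalence relation on $H$, and it depends measurably on $\omega$. It holds exactly when $\Pi$ misses the region between the graphs of $\psi(x)/r$ and $\psi(y)/r$. For fixed $r$ we therefore have
\begin{equation}\label{eq:poisson}
 \PP(x\sim_\omega y)=e^{-\|\psi(x)-\psi(y)\|_1/r}\leq e^{-d(x,y)^a/r}.
\end{equation}
Let $\mu$ be the product of $\PP$ with the measure $\theta r^{\theta-1}dr$ on $(0,\infty)$. Rescaling $r$ gives
\[
 \mu\{\omega:x\not\sim_\omega y\}=\|\psi(x)-\psi(y)\|_1^\theta\int_0^\infty(1-e^{-1/r})\,\theta r^{\theta-1}\,dr\lesssim d(x,y),
\]
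where the integral converges because $0<\theta<1$. Let $F$ be the map given by Proposition~\ref{prop:cells}.

Take $u\neq v$, and put $D=d(u,v)$, $\Delta=\|F(u)-F(v)\|_1$ and $L=\log(4D)>1$. List the points of $S$ as $z_1,\dots,z_n$ in any order. A walk of length at most $D$ visits them all, so $n\leq D+1\leq2D$. For $j\geq2$, let $d_j=\min_{i<j}d(z_i,z_j)$. Joining each such $z_j$ to a nearest predecessor gives a spanning tree of $S$ of length $\sum_jd_j$. In a finite tree, any two vertices are joined by a walk that visits every vertex and uses each edge at most twice. Thus
\begin{equation}\label{eq:tree}
 W(u,v)\leq2\sum_{j=2}^nd_j.
\end{equation}

Now $N_\omega(S)-1$ counts the indices $j\geq2$ for which $z_j$ shares a cell with none of its predecessors. If $r\leq d_j^a/L$, then by \eqref{eq:poisson} and the union bound, the index $j$ is counted with probability at least $1-ne^{-L}\geq1/2$. Integrating over these $r$, summing over $j$ and using \eqref{eq:tree}, we find
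\[
 \int\big(N_\omega(S)-1\big)\,d\mu(\omega)\geq\frac12\sum_{j=2}^n\left(\frac{d_j^a}{L}\right)^\theta
 \geq\frac1{2L}\bigg(\sum_{j=2}^nd_j\bigg)^{a\theta}\geq\frac{W(u,v)^{a\theta}}{4L}.
\]
One of the two terms on the right of \eqref{eq:word} is at least $D/2$, so \eqref{eq:main} yields
\[
 \Delta\geq\frac{W(u,v)^{a\theta}}{4L}+\bigg(\sum_{z\in H}d(f(z),g(z))\bigg)^b
 \gtrsim\frac{D^{\min\{a\theta,b\}}}{\log(4D)}.
\]
Hence $\alpha_1^*(G\wr H)\geq\min\{a\theta,b\}$. Letting $\theta\uparrow1$, $a\uparrow\alpha_1^*(H)$ and $b\uparrow\alpha_1^*(G)$ proves the equality. The bound for general $p$ follows from \eqref{eq:p}.
\end{proof}

\begin{rmk}
The exponent of $G\wr H$ need not be attained even when those of $G$ and $H$ are. Indeed, $(\Z/2\Z)\wr\Z^2$ has no bi-Lipschitz embedding into $L_1$ \cite{ACCNNW}.
\end{rmk}

\end{document}
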